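\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathfrak P}
\newcommand{\p}{\mathfrak p}
\newcommand{\oo}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\Nn}{\mathcal N}
\newcommand{\gal}{\mathrm{Gal}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\rt}{\mathrm{R}_t}
\newcommand{\R}{\mathrm{R}}
\newcommand{\cl}{\mathrm{Cl}}
\newcommand{\br}{\mathrm{Br}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\sha}{\mathrm{Sha}}
\renewcommand{\hom}{\mathrm{Hom}}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Det}{Det}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defn}[teo]{Definition}
\newtheorem*{mainteo}{Theorem}

\title{Steinitz classes and Galois module classes of tame solvable extensions of number fields}
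\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}
The ring of integers of a tame Galois extension $K/k$ with group $G$ has a class in the locally free class group of $\oo_k[G]$. This class determines the Steinitz classes over $k$ of $K$ and of all intermediate fields. We prove that, for every number field $k$ and every finite solvable group $G$, the classes obtained in this way form a subgroup. It follows that the corresponding Steinitz classes form a group, for Galois and non-Galois extensions alike, and we compute this group whenever $G$ has odd order.

The main tool is an existence theorem for embedding problems with solvable kernel, in which every ramified prime that has not been prescribed splits completely in a given field.

\section*{Introduction}

If $K/k$ is an extension of number fields, the determinant of the projective $\oo_k$-module $\oo_K$ is an ideal class $\st(K/k)$, the \emph{Steinitz class}. If $K/k$ is tame and Galois, with its Galois group identified with $G$, then $\oo_K$ is locally free over $\oo_k[G]$ by Noether's theorem. It thus has a finer invariant, its class $[\oo_K]$ in the locally free class group. Letting $K$ run over the tame $G$-extensions of $k$, we get two sets of \emph{realizable classes}:
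\[\rt(k,G)=\{\st(K/k)\}\subseteq\cl(k),\qquad \R(\oo_k[G])=\{[\oo_K]\}\subseteq\cl(\oo_k[G]).\]
Both are conjectured to be groups (see \cite{BGS}). The conjecture for the second set implies the one for the first.

Cobbe \cite{Cobbe} proved that $\rt(k,G)$ is a group for the $A'$-groups of odd order, which are certain solvable groups with abelian Sylow subgroups. Caputo and Cobbe \cite{CC} added the groups of order dividing $l^4$, for an odd prime $l$, and proposed a formula for all groups of odd order. McCulloh \cite{McCulloh} proved that $\R(\oo_k[G])$ is a group for abelian $G$, and some metabelian groups are treated in \cite{BS}. Agboola and McCulloh \cite[Theorem E]{AM} proved it when $|G|$ is odd and prime to both the class number and the number of roots of unity of $k$. They asked about a similar result for all solvable groups. We obtain one, with no hypothesis on $k$.

\begin{mainteo}
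For every number field $k$ and every finite solvable group $G$, the set $\R(\oo_k[G])$ is a subgroup of $\cl(\oo_k[G])$.
\end{mainteo}

This is Theorem \ref{main}, which also describes the subgroup. As a consequence the tuples $(\st(K^H/k))_{H\leq G}$ form a group, and in particular so does $\rt(k,G)$. For groups of odd order we prove the formula of Caputo and Cobbe and extend it to the fields $K^H$ (Theorem \ref{steinitz}). We do not settle the conjectures for nonsolvable groups. There, even the nonemptiness of the two sets would solve the inverse Galois problem.

The Grunwald problem was solved, up to the Brauer--Manin obstruction, by Harpaz and Wittenberg \cite{HW} for supersolvable groups and by Demeio \cite{Demeio} for solvable groups. These theorems prescribe an extension at finitely many places, whereas $[\oo_K]$ depends on all the ramified primes. Theorem \ref{embedding} gives the control we need at the other places. We prove it by Galois cohomology, without using the results of those papers, but we owe them important ideas. The descent along the derived series follows their strategy. The removal of the last obstruction, by a triple difference and a combinatorial lemma of Smith \cite{Smith}, is Demeio's idea. Furthermore, Proposition \ref{cyclic} adapts a pigeonhole argument of Shafarevich (see \cite[Chapter IX]{NSW} and \cite{Demeio}), and Lemma \ref{formal} is a form of Harari's formal lemma \cite{Harari}. The Brauer--Manin pairing for embedding problems is studied in \cite{PS}, and residues like those of Lemma \ref{twist} in \cite{LS}. Our treatment of resolvends follows \cite{McCulloh} and \cite{AM}.

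\section{Preliminary results}

We write $\Omega=\gal(\bar k/k)$ and $\Omega_K=\gal(\bar k/K)$, and $\mu$ is the group of roots of unity of $\bar k$. The fields called $F,K,K_0,K_1,\dots$ are finite Galois extensions of $k$, and ``split'' means ``completely split''. For a place $v$ of $k$, $\Omega_v$ is a decomposition group and $\oo_v$ is the ring of integers of $k_v$, with $\oo_v=k_v$ if $v$ is infinite. Cochains are continuous and are written additively. We put $M^\vee=\hom(M,\Q/\Z)$ and $\hat M=\hom(M,\mu)$.

\subsection{Steinitz classes and Galois module classes}

Let $T$ be the $k$-torus of units of the centre of $k[G]$, and let $\Det$ be the reduced norm, with values in $T$. We use Fr\"ohlich's description of the class group \cite[Chapter I, \S2]{Frohlich}.

\begin{teo}\label{homdescription}
We have $\cl(\oo_k[G])\cong T(\A_k)/T(k)\prod_v\Det(\oo_v[G]^*)$. If $P$ is locally free of rank one, $r$ generates $P\otimes k$ and $x_vr$ generates $P\otimes\oo_v$, with $x_v\in k_v[G]^*$, then the class of $P$ is represented by $(\Det x_v)_v$.
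\end{teo}

Let $K$ be the $G$-Galois algebra given by a homomorphism $\phi:\Omega\to G$. The resolvend map $a\mapsto\sum_g g(a)g^{-1}$ identifies $K$, as a left $k[G]$-module, with
\[\{r\in\bar k[G]:\ {}^\gamma r=r\phi(\gamma)\text{ for all }\gamma\in\Omega\},\]
where $\gamma$ acts on the coefficients. The integers of $K$ correspond to the $r$ with integral coefficients, and the generators of $K$ to the invertible $r$. The same holds over $k_v$.

For a subgroup $H$ and an element $\tau$ of $G$, let $\ind_H(\tau)$ be $[G:H]$ minus the number of orbits of $\tau$ on $G/H$.

\begin{lemma}\label{forget}
There is a homomorphism $\cl(\oo_k[G])\to\cl(k)$ which sends $[\oo_K]$ to $\st(K^H/k)$ for every tame $G$-extension $K/k$. If $|G|$ is odd and $\tau_\p$ generates an inertia group at $\p$, then $\st(K^H/k)$ is the class of $\prod_\p\p^{\ind_H(\tau_\p)/2}$.
\end{lemma}

\begin{proof}
The functor $P\mapsto P^H$ is additive and takes free $\oo_k[G]$-modules to free $\oo_k$-modules, which gives the homomorphism. By Artin's formula \cite{Artin}, $\st(K^H/k)$ is the class of the square root of $\delta^{-1}\prod_\p\p^{\ind_H(\tau_\p)}$, where $\delta$ is the discriminant of a $k$-basis. If $|G|$ is odd, then $\delta$ is a square.
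\end{proof}

\subsection{Galois cohomology}

Since $\bar k^*/\mu$ is uniquely divisible, $H^2(\Omega,\mu)=\br(k)$, and $H^3(\Omega,\mu)=H^3(\Omega,\bar k^*)=0$ by a theorem of Tate (see \cite[Chapter VIII]{NSW}).

By an \emph{extension with kernel $N$} we mean an exact sequence of profinite groups $1\to N\to\E\to\Omega\to1$ with $N$ finite. A \emph{global section} is a continuous homomorphic section over $\Omega$, and a \emph{local section} $s_v$ is one over a decomposition group at $v$. Local sections are \emph{conjugate} if their images are conjugate in $\E$.

A \emph{level} is an open normal subgroup $U$ of $\E$ with $U\cap N=1$. It centralizes $N$ and maps isomorphically onto a group $\Omega_{k_U}$. A section at a finite place is \emph{$U$-unramified} if it maps the inertia group into $U$. An \emph{adelic section} is a family $s=(s_v)_v$ whose members are almost all $U$-unramified; this does not depend on $U$. For $b\in H^2(\E,\mu)$ we put $b(s_v)=\inv_v(s_v^*b)$, which depends only on the conjugacy class of $s_v$.

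\begin{lemma}\label{smalllevel}
Let $b\in H^2(\E,\mu)$ and let $U$ be a sufficiently small level. Then $b(s_v)=0$ if $s_v$ is $U$-unramified, and also if the image of $s_v$ lies in $\langle x\rangle\times U$ for some $x\in N$.
\end{lemma}

\begin{proof}
For small $U$ the class $b$ comes from $H^2(\E/U,\mu^U)$, and $\hat\Z$ has cohomological dimension $1$. Moreover $\varinjlim_UH^2(\langle x\rangle\times U,\mu)=H^2(\langle x\rangle,\mu)=0$, as $\mu$ is divisible.
\end{proof}

Thus $\langle b,s\rangle=\sum_vb(s_v)$ is a finite sum. We say that $s$ is \emph{orthogonal} to $b$ if it vanishes. By reciprocity this holds if $b$ comes from $\br(k)$ or if $s$ comes from a global section.

Let $Z$ be a central subgroup of $N$ which is normal in $\E$. We say that $b$ has \emph{type} $y\in H^1(k,\hat Z)$ along $Z$ if $b|_Z=0$ and the image of $b$ in the term $H^1(\E/Z,\hat Z)$ of the Hochschild--Serre spectral sequence is the inflation of $y$. The classes of type $0$ are those inflated from $\E/Z$. Represent $b$ by a group extension
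\begin{equation}\label{X}1\to\mu\to X\to\E\to1.\end{equation}
If the preimage of $Z$ is central in the preimage of $N$, then $b$ has a type. Indeed $X$ then splits over $Z$, and $N$ acts trivially on the splittings.

Now let $\D$ be an extension with abelian kernel $Z$. As $H^3(\Omega,\mu)=0$, every $y\in H^1(k,\hat Z)$ is the type of a class $b_y\in H^2(\D,\mu)$, unique modulo $\br(k)$. An adelic section $t$ of $\D$ therefore defines a character $\chi_{\D,t}(y)=\langle b_y,t\rangle$.

\begin{prop}\label{PT}
Consider the pairs $(\D,t)$ with a given finite $\Omega$-module $Z$ as kernel, up to equivalence of extensions and conjugation of each $t_v$ by $Z$. Then $(\D,t)\mapsto\chi_{\D,t}$ is a bijection onto $H^1(k,\hat Z)^\vee$.
\end{prop}

\begin{proof}
Under the Baer sum the pairs form a group. It maps onto $\sha^2(k,Z)$, and the kernel is the cokernel of $H^1(k,Z)\to\prod'_vH^1(k_v,Z)$. Let $z:\D\to Z$ be the coordinate given by a set-theoretic section, so that $dz$ is inflated from $\Omega$. Up to sign, $b_y$ is represented by $z\cup y-\eta$, where $\eta\in C^2(\Omega,\mu)$ and $d\eta=dz\cup y$. Hence our map is a homomorphism. Up to sign it induces the sum of the local pairings on the cokernel, and Tate's pairing on $\sha^2(k,Z)\times\sha^1(k,\hat Z)$. By Poitou--Tate duality \cite[Theorem I.4.10]{Milne}, these identify the cokernel with $(H^1(k,\hat Z)/\sha^1(k,\hat Z))^\vee$ and $\sha^2(k,Z)$ with $\sha^1(k,\hat Z)^\vee$.
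\end{proof}

For a homomorphism $\iota:\mu_e\to N$ we put
\[\Nn_\iota=\{g\in\E:\ g\iota(\zeta)g^{-1}=\iota(g\zeta)\text{ for all }\zeta\in\mu_e\}.\]
Given $b$, lift $\iota$ to a homomorphism $\tilde\iota:\mu_e\to X$. The formula
\[g\,\tilde\iota(g^{-1}\zeta)\,g^{-1}=\zeta^{\kappa_{b,\iota}(g)}\,\tilde\iota(\zeta)\]
defines a character $\kappa_{b,\iota}:\Nn_\iota\to\Z/e\Z$, additive in $b$ and independent of the lift. If $s_v$ has image in $\Nn_\iota$ and $a\in k_v^*$ has Kummer cocycle $\xi(g)=g(\sqrt[e]a)/\sqrt[e]a$, then $g\mapsto\iota(\xi(g))s_v(g)$ is a local section. We denote it by $s_v[\iota,a]$.

\begin{lemma}\label{twist}
We have $b(s_v[\iota,a])=b(s_v)+\inv_v((\kappa_{b,\iota}\circ s_v)\cup\xi)$. Up to a universal sign, the last term is the value of $\frac1e\kappa_{b,\iota}\circ s_v$ on the norm residue symbol of $a$.
\end{lemma}

\begin{proof}
Lift $s_v$ to a map $\tilde s:\Omega_v\to X$, and $s_v[\iota,a]$ to $\tilde\iota(\xi(g))\tilde s(g)$. Moving $\tilde s(g)$ past $\tilde\iota(\xi(h))$ shows that the two factor sets differ by $(g\xi(h))^{\kappa_{b,\iota}(s_v(g))}$, which is the cup product. The second statement is local class field theory.
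\end{proof}

\subsection{Class field theory}

\begin{lemma}\label{involutions}
For every $K_0$ there is $K\supseteq K_0$ such that each involution of $\gal(K/k)$ acts on $K_0$ as the identity or as a complex conjugation.
\end{lemma}

\begin{proof}
The intersection of the closed sets $\{g\in\Omega:g^2\in\Omega_K\}$ consists of $1$ and the complex conjugations, by the Artin--Schreier theorem. We conclude by compactness.
\end{proof}

Let $M$ be a finite $\Omega$-module of exponent $m$, let $d=2m$, and fix a generator $\zeta$ of $\mu_d$. Choose $K_0\supseteq k(\mu_d)$ such that $\Omega_{K_0}$ acts trivially on $M$. Take $K$ as in Lemma \ref{involutions} and put $\Gamma=\gal(K/k)$. Choose a surjection of $\Omega$-modules
\begin{equation}\label{L}L=\bigoplus_{i=1}^r(\Z/d\Z)[\Gamma]\,e_i\longrightarrow M\end{equation}
such that the images of the $e_i$ generate $M$ as an abelian group.

\begin{prop}\label{cyclic}
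Let $K_1\supseteq K$, and let $S$ be a finite set of places containing the infinite ones, the divisors of $d$ and those ramified in $K_1$. Let $g_1,\dots,g_r\in[\Omega_K,\Omega_K]$. Let $t_v\in H^1(k_v,L)$, for $v\in S$, satisfy
\[\sum_{v\in S}\inv_v(t_v\cup y)=0,\qquad\sum_{v\in S}\inv_v\nu(t_v\cup t_v)=0\]
for all $y\in H^1(K_1/k,\hat L)$ and $\nu\in\hom_\Omega(L\otimes L,\mu)$.

Then there are disjoint sets $P_1,\dots,P_r$, each of $d+1$ places outside $S$, and a cocycle $\theta:\Omega\to L$ with localizations $t_v$ on $S$, unramified outside $S\cup\bigcup P_i$, such that for $v\in P_i$ and a suitable choice of $\Omega_v$:
\begin{enumerate}
\item[(a)] the Frobenius acts on $K_1$ as $g_i$, so that $\Omega_v\subseteq\Omega_K$;
\item[(b)] on inertia, $\theta$ is $e_i$ times the Kummer character of a uniformizer (with $\mu_d$ identified with $\Z/d\Z$ by $\zeta$);
\item[(c)] the image of $\theta(\Omega_v)$ in $M$ is generated by the image of $e_i$.
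\end{enumerate}
\end{prop}

\begin{proof}
By Shapiro's lemma and Kummer theory, a class in $H^1(k,L)$ is a tuple $(x_1,\dots,x_r)$ of elements of $K^*/K^{*d}$. Its restriction to $\Omega_K$ is $\sum_{j,\gamma}\chi_{j,\gamma}\,\gamma e_j$, where $\chi_{j,1}$ is the Kummer character of $x_j$ and $\chi_{j,\gamma}$ is a multiple of that of $\gamma x_j$. Likewise $(t_v)$ is given by ideles $\xi_1,\dots,\xi_r$ of $K$ supported above $S$. Let $K_2$ be the maximal abelian extension of $K$ of exponent $d$ unramified outside $S$. The first hypothesis says that the Artin symbols of the $\xi_i$ are trivial on $K_1\cap K_2$. The second gives, for the Hilbert symbols of order $d$,
\begin{equation}\label{hilbert}\prod_{w|S}(\gamma\xi_j,\xi_i)_w=1\qquad\text{for all $i,j$ and all $\gamma\in\Gamma$.}\end{equation}

Take a prime $\P$ of $K$, over a split place outside $S$, whose Frobenius is $g_i$ on $K_1$ and the inverse of the Artin symbol of $\xi_i$ on $K_2$. By class field theory there is $\Pi\in K^*$ which equals $\xi_i$ above $S$ modulo $d$-th powers, and whose valuations outside $S$ are, modulo $d$, equal to $1$ at $\P$ and to $0$ elsewhere. We call $\Pi$ a \emph{prime element of kind $i$}. We write $[x,\Pi]\in\mu_d$ for the power residue symbol of $x$ at $\P$, defined if $d$ divides the valuation of $x$ at $\P$.

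Suppose finitely many prime elements $\Pi'$ are given, over distinct places of $k$. The $d$-th roots of the $\gamma\Pi'$ are independent over $K_1K_2$, because of their ramification. So Chebotarev's theorem gives a prime element $\Pi$ of any kind, over a new place, for which \emph{all the symbols $[\gamma\Pi',\Pi]$ have prescribed values}.

By (\ref{hilbert}) and the product formula, the symbol $[\ ,\ ]$ is symmetric on conjugates of prime elements which belong to distinct primes of $K$. It is also $\Gamma$-equivariant. Let $\Gamma'=\Gamma\setminus\gal(K/K_0)$. For $h:\Gamma'\to\mu_m$ put $h^*(\gamma)=\gamma h(\gamma^{-1})$, and define
\[\ell(\Pi,\Pi'):\Gamma'\to\mu_m,\qquad\gamma\mapsto[\gamma\Pi,\Pi']^2.\]
Then $\ell(\Pi',\Pi)=\ell(\Pi,\Pi')^*$. An involution $\gamma\in\Gamma'$ inverts $\mu_d$, so
\[[\gamma\Pi,\Pi]=\gamma[\Pi,\gamma\Pi]=[\gamma\Pi,\Pi]^{-1}.\]
Thus $\sigma=\ell(\Pi,\Pi)$ satisfies $\sigma^*=\sigma$ and is trivial on involutions. Choosing one element in each pair $\{\gamma,\gamma^{-1}\}$, we can write every such function as $\sigma=h_\sigma h_\sigma^*$.

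For $i=1,\dots,r$ in turn, we look for prime elements $\Pi_1,\dots,\Pi_{d+1}$ of kind $i$ with the same function $\sigma$, such that, with indices modulo $d+1\geq3$,
\[\ell(\Pi_a,\Pi_{a+1})=h_\sigma^{-1},\qquad\ell(\Pi_a,\Pi_b)=1\text{ if }b\neq a,a\pm1.\]
We also ask that $[\gamma\Pi',\Pi_a]=1$ for all $\gamma\in\Gamma$ and all $\Pi'$ chosen for smaller $i$. To find them we keep one list for each possible $\sigma$, initially empty. We choose a new prime element which has, for all the lists at once, the symbols required of the next member of that list. We then append it to the list of its own $\sigma$. After finitely many steps some list has $d+1$ members.

Let $x_i$ be their product and $P_i$ the set of places below them. Above $S$ we have $x_i\equiv\xi_i^{d+1}\equiv\xi_i$, and (a) and (b) are clear. Finally $\prod_a\ell(\Pi_a,\Pi_b)=\sigma h_\sigma^{-1}(h_\sigma^*)^{-1}=1$. So at the prime of $\Pi_b$ the character $\chi_{j,\gamma}$ vanishes modulo $m$, unless $j=i$ and $\gamma\in\gal(K/K_0)$. These $\gamma$ act trivially on $M$, and (c) follows.
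\end{proof}

We call the places in $\bigcup P_i$ the \emph{auxiliary places} of $\theta$.

\section{Main results}

\subsection{Rigid classes and admissible sections}

Let $\E$ be an extension with kernel $N$.

\begin{defn}
A class $b\in H^2(\E,\mu)$ is \emph{$K$-rigid} if, for almost all places $v$ split in $K$, we have $b(s_v)=0$ for every local section $s_v$.
\end{defn}

\begin{lemma}\label{rigid}
Let $b$ be $K$-rigid, let $n$ be a multiple of $|N|$ and let $U$ be a level with $k_U\supseteq K(\mu_n)$.
\begin{enumerate}
\item[(a)] Commuting elements of $N$ have commuting lifts in the group $X$ of (\ref{X}).
\item[(b)] The class $b$ is represented by a cocycle $\beta-\eta$, where $\beta\in C^2(\E/U,\mu_n)$ and $\eta\in C^2(\Omega,\mu)$.
\end{enumerate}
In particular there are finitely many $K$-rigid classes modulo $\br(k)$.
\end{lemma}

\begin{proof}
In the preimage of $N$ the subgroup $\mu$ is central of index $|N|$, so the $n$-th power map is a homomorphism to $\mu$ (a power of the transfer). Its kernel $Y$ is an extension of $N$ by $\mu_n$, on which $\E$ acts by conjugation.

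Let $g\in N\times U$ commute with $x\in N$, and let $\iota:\mu_n\to N$ send a generator to $x$. Then $g\in\Nn_\iota$, and $\kappa_{b,\iota}$ vanishes on a level $U'\subseteq U$. By Chebotarev's theorem, infinitely many $v$ have a $U'$-unramified section $s_v$ which maps the Frobenius into $gU'$. These $v$ split in $K$. Lemma \ref{twist}, applied to a uniformizer, gives $\kappa_{b,\iota}(g)=0$. So $g$ fixes the lifts of $x$ in $Y$. This proves (a), and shows that $U$ acts trivially on $Y$.

Choose a continuous set-theoretic section $\sigma:\Omega\to\E$ such that $\sigma(g)U$ depends only on $g|_{k_U}$. Choose a continuous lift $\tilde\sigma:\Omega\to X$ and lifts $\tilde x\in Y$ of the $x\in N$. Write
\[\sigma(g)\sigma(h)=c_{g,h}\,\sigma(gh),\qquad\tilde\sigma(g)\tilde\sigma(h)=\eta(g,h)^{-1}\,\tilde c_{g,h}\,\tilde\sigma(gh).\]
Consider the section $x\sigma(g)\mapsto\tilde x\tilde\sigma(g)$ of $X$. Its factor set at $(x\sigma(g),y\sigma(h))$ is $\eta(g,h)^{-1}$ times the quotient of $\tilde x\cdot{}^{\sigma(g)}\tilde y\cdot\tilde c_{g,h}$ by the chosen lift of its image in $N$. This quotient lies in $\mu_n$ and depends only on the arguments modulo $U$, which proves (b).
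\end{proof}

We now fix a level $U_0$, a field $F$, a finite set $S_0$ of places containing the infinite ones, and local sections $s_v^0$ for $v\in S_0$. We assume that
\begin{equation}\label{real}\text{for every real place $v$, the image of $s^0_v$ centralizes $N$.}\end{equation}

\begin{defn}
A local section at $v\in S_0$ is \emph{admissible} if it is conjugate to $s_v^0$. A local section at $v\notin S_0$ is \emph{admissible} if it is $U_0$-unramified or $v$ splits in $F$. An adelic or global section is admissible if it is so at every place.

Given a morphism of extensions $\E'\to\E$, a section of $\E'$ is admissible if its image is. We call $\E'$ \emph{unobstructed} if every finite subset of $H^2(\E',\mu)$ is orthogonal to some admissible adelic section.
\end{defn}

\begin{lemma}\label{formal}
Let $K\supseteq F$. If an admissible adelic section $s$ of $\E'$ is orthogonal to all $K$-rigid classes, then $\E'$ is unobstructed.
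\end{lemma}

\begin{proof}
A finite subset of $H^2(\E',\mu)$ generates a finite group $B$. Consider the characters of $B$ which have the form $b\mapsto b(s'_v)$ for infinitely many $v$ split in $K$. A class killed by all of them is $K$-rigid, so $-\langle\,\cdot\,,s\rangle$ is a sum of such characters. We realize its terms by sections $s'_v$ at distinct split places outside $S_0$ at which $s_v$ kills $B$. Replacing $s_v$ by $s'_v$ there gives an admissible section orthogonal to $B$.
\end{proof}

\subsection{Embedding problems with solvable kernel}

We keep this notation, and put $N'=[N,N]$, $A=N/N'$ and $\D_A=\E/N'$. A \emph{cover} is an extension $\D_M$ with abelian kernel $M$, together with a surjective morphism $\D_M\to\D_A$. We put $\E_M=\E\times_{\D_A}\D_M$, so that $\E_M/N'=\D_M$, and we call $N_M$ the kernel of the extension $\E_M$. The cover is \emph{unobstructed} if $\E_M$ is.

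\begin{lemma}\label{cover}
Let $\D_M$ be an unobstructed cover. Every surjection $L\to M$ of finite $\Omega$-modules is induced by a morphism $\D_L\to\D_M$ with $\D_L$ unobstructed.
\end{lemma}

\begin{proof}
Let $Z$ be the kernel of $L\to M$. Choose $K\supseteq F(\mu_{|L|})$ such that $\Omega_K$ acts trivially on $L$. The kernel of $H^1(k,\hat M)\to H^1(k,\hat L)$ is finite. By Lemma \ref{rigid} we can choose an admissible adelic section $s$ of $\E_M$ orthogonal to the $b_y$ with $y$ in this kernel and to all $K$-rigid classes. The character of $H^1(k,\hat M)$ defined by $s$ then comes from a character of $H^1(k,\hat L)$. By Proposition \ref{PT} there is a morphism $\D_L\to\D_M$, inducing $L\to M$, such that $s$ lifts to an adelic section $\tilde s$ of $\E_L$.

If a finite place $v\nmid|L|$ splits in $K$, then $\hom(\Omega_v,L)\to\hom(\Omega_v,M)$ is the surjection $L^2\to M^2$. So every local section of $\E_M$ at $v$ lifts to $\E_L$. Hence a class on $\E_M$ is $K$-rigid if its inflation to $\E_L$ is.

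The group $Z$ is central in $N_L$. By Lemma \ref{rigid}(a), each $K$-rigid class $b$ on $\E_L$ has a type $y$ along $Z$. If $y=0$, then $b$ is inflated from a $K$-rigid class, and $\langle b,\tilde s\rangle=0$. So there is $\chi\in H^1(k,\hat Z)^\vee$ with $\langle b,\tilde s\rangle=\chi(y)$ for all $K$-rigid $b$. Write $\chi=\chi_{\D,t}$, where $\D$ has kernel $Z$.

Let $\D'_L$ and $\E'_L$ be the quotients of $\D_L\times_\Omega\D$ and $\E_L\times_\Omega\D$ by the diagonal copy of $Z$. Then $\D'_L\to\D_M$ again induces $L\to M$, and $(\tilde s,t)$ gives an admissible adelic section $s'$ of $\E'_L$. Let $b'$ be a $K$-rigid class on $\E_L'$, of type $y$. On $\E_L\times_\Omega\D$ the class $b'+b_y$ has type $y$ along $Z\times0$ and type $0$ along $0\times Z$. It is thus inflated from a class $b$ on $\E_L$ of type $y$. This class is $K$-rigid, because $b'$ is and $b_y(t_v)=0$ for almost all $v$. Therefore
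\[\langle b',s'\rangle=\langle b,\tilde s\rangle-\langle b_y,t\rangle=0,\]
and $\D'_L$ is unobstructed by Lemma \ref{formal}.
\end{proof}

Let $n=|N|$, fix a level $U\subseteq U_0$ with $k_U\supseteq F(\mu_n)$, and put $Q=\E/U$ and $\Delta=Q/N'$. Let $B$ be the finite group of the cochains $\beta\in C^2(Q,\mu_n)$ whose coboundary is inflated from a $3$-cocycle $\omega_\beta$ of $\Delta$. For $J\subseteq\{1,2,3\}$ put $\varepsilon_J=(-1)^{3-|J|}$ and define the homomorphism
\[\pi_J:A^3\rtimes\Delta\to\Delta,\qquad(a_1,a_2,a_3,\delta)\mapsto\Big(\sum_{i\in J}a_i\Big)\delta.\]
We regard the coordinates $a_i$ as $1$-cocycles on $A^3\rtimes\Delta$.

\begin{lemma}\label{cubic}
There is a homomorphism $B\to\hom_\Delta(A^{\otimes3},\mu_n)$, $\beta\mapsto\alpha_\beta$, such that
\[\sum_J\varepsilon_J\pi_J^*\omega_\beta=\alpha_\beta(a_1\cup a_2\cup a_3)+d\lambda_\beta,\]
where the cochain $\lambda_\beta$ vanishes on each of the three subgroups $a_i=0$. If $\alpha_\beta=0$, the class of $\omega_\beta$ pulls back to zero under every homomorphism $\Z^t\to A$.
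\end{lemma}

\begin{proof}
Let $p_i$ be the endomorphism which replaces $a_i$ by $0$. The idempotent $p=\prod_i(1-p_i^*)$ acts on cochains and on the Hochschild--Serre spectral sequence, and the left side is $p\,\pi_{\{1,2,3\}}^*\omega_\beta$. By the K\"unneth formula, $pH^j(A^3,\mu_n)$ is zero for $j<3$ and is $\hom(A^{\otimes3},\mu_n)$ for $j=3$. So restriction identifies $pH^3(A^3\rtimes\Delta,\mu_n)$ with $\hom_\Delta(A^{\otimes3},\mu_n)$, the inverse being $\alpha\mapsto\alpha(a_1\cup a_2\cup a_3)$. This gives the formula, in which we may replace $\lambda_\beta$ by $p\lambda_\beta$. The map $\omega_\beta|_A\mapsto\alpha_\beta$ is natural in the abelian group $A$. For $\Z^t$ it is the inclusion of $H^3(\Z^t,\mu_n)=\hom(\bigwedge^3\Z^t,\mu_n)$ into the trilinear maps, whence the last statement.
\end{proof}

Let $B_0=\{\beta\in B:\alpha_\beta=0\}$.

\begin{lemma}\label{kill}
If $\E$ is unobstructed, there is an unobstructed cover $\D_M$ such that $\omega_\beta$ is trivial in $H^3(\D_M,\mu)$ for all $\beta\in B_0$.
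\end{lemma}

\begin{proof}
The group $H^3(\D_M,\mu)$ has a filtration, natural in the cover, whose graded pieces are subquotients of
\[H^3(M,\mu),\quad H^1(k,\hom(\textstyle\bigwedge^2M,\mu)),\quad H^2(k,\hat M),\quad H^3(k,\mu)=0.\]
By Lemma \ref{cover} it suffices to find successive surjections $A_3\to A_2\to A_1\to A$, each of which moves our finitely many classes one step down.

Let $\Gamma_1$ be the image of $\Omega$ in $\mathrm{Aut}(A)$, and map $\Z[\Gamma_1]^r$ onto $A$. We have $H^3(\Z^t,\mu_n)=\varinjlim_mH^3((\Z/m\Z)^t,\mu_n)$. So by Lemma \ref{cubic} the classes vanish on $A_1=(\Z/m\Z)[\Gamma_1]^r$ for a suitable multiple $m$ of $n$. By (\ref{real}), complex conjugations act trivially on $A$, hence on $A_1$.

Next we must kill finitely many cocycles $f:\Omega\to\hom(\bigwedge^2A_1,\mu_m)$. Choose $K_0$ such that they and the actions on $A_1$ and $\mu_m$ factor through $\gal(K_0/k)$. Take $K$ as in Lemma \ref{involutions}, put $\Gamma=\gal(K/k)$, and let $A_2=(\Z/m\Z)[\Gamma]^r$. The group $\Gamma$ freely permutes the natural $\Z/m\Z$-basis of $A_2$. So $\hom(\bigwedge^2A_2,\mu_m)$ is a sum of modules induced from the stabilizers of the unordered pairs $\{x,x'\}$ of basis elements. By Shapiro's lemma the components of $f$ are the cocycles $\gamma\mapsto f(\gamma)(x\wedge x')$ on these stabilizers. If a stabilizer is nontrivial, an involution exchanges $x$ and $x'$. They then have the same image in $A_1$, so the component is zero.

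Finally, finitely many classes of $H^2(k,\hat A_2)$ vanish over some field $K_1$. By Shapiro's lemma they vanish for $A_3=A_2\otimes\Z[\gal(K_1/k)]$.
\end{proof}

The classes outside $B_0$ will be handled with Smith's lemma.

\begin{lemma}\label{smith}
Let $\Lambda$ be a finite abelian group. For large $q$ there is a function $f:\{1,\dots,q\}^3\to\Lambda$ such that $f+f_1+f_2+f_3$ has a zero whenever each $f_a$ is independent of the $a$-th variable.
\end{lemma}

\begin{proof}
At most $|\Lambda|^{3q^2}(|\Lambda|-1)^{q^3}$ of the $|\Lambda|^{q^3}$ functions lack this property.
\end{proof}

\begin{teo}\label{embedding}
Assume (\ref{real}) and that $N$ is solvable. If some admissible adelic section of $\E$ is orthogonal to all $F$-rigid classes, then $\E$ has an admissible global section.
\end{teo}

\begin{proof}
We use induction on $|N|$, the case $N=1$ being trivial. It suffices to find an extension $\E'\subseteq\E$ with kernel $N'$, and an admissible adelic section $s'$ of $\E'$ orthogonal to its $F$-rigid classes. The inductive hypothesis then applies to $\E'$, with the data $U_0\cap\E'$, $F$, $S_0$ and $(s'_v)_{v\in S_0}$.

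\medskip\noindent\emph{Step 1: the covers.}
By Lemma \ref{formal}, $\E$ is unobstructed. Take $\D_M$ as in Lemma \ref{kill}. For $\beta\in B_0$ write $\omega_\beta=d\beta'$ on $\D_M$, and let $b_\beta\in H^2(\E_M,\mu)$ be the class of $\beta-\beta'$. Take $d$, $\zeta$, $K$ and $L\to M$ as in (\ref{L}), and an unobstructed $\D_L\to\D_M$ as in Lemma \ref{cover}.

For a free $(\Z/d\Z)[\gal(K/k)]$-module, $H^2$ is a sum of copies of $\br(K)[d]$ and so satisfies the Hasse principle. As $\D_L$ has an adelic section, it splits. We fix a splitting $\D_L=L\rtimes\Omega$, which also splits $\D_M$ and $\D_A$, and we identify sections with cocycles. We use the same letter for an element of $L$, or a cocycle, and for its images in $M$ and $A$.

Choose a level $U_1$ of $\E_M$ which maps into $U$ and into the subgroup $\Omega$ of $\D_M$. Take it so small that Lemma \ref{smalllevel} holds for the $b_\beta$ and that $K_1=k_{U_1}$ contains $K(\mu_{|N_M|})$. Let $z:\D_L\to L$ be the coordinate cocycle. Choose an admissible adelic section of $\E_L$ orthogonal to the $b_\beta$ and to the classes $z\cup y$ and $\nu(z\cup z)$, for $y$ and $\nu$ as in Proposition \ref{cyclic}. Call $s$ and $t$ its images in $\E_M$ and $\D_L$. Let $S\supseteq S_0$ be a finite set containing the divisors of $d|N_M|$, outside which $s_v$ is $U_1$-unramified and $t_v$ is unramified.

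\medskip\noindent\emph{Step 2: a family of cocycles.}
Put $\Lambda=(B/B_0)^\vee$ and take $q$ and $f$ as in Lemma \ref{smith}. By the definition of $B_0$, the homomorphism
\[\Phi:A^{\otimes3}\to\Lambda,\qquad\Phi(x)(\beta)=\tfrac1d\log_\zeta\alpha_\beta(x),\]
is surjective.

Proposition \ref{cyclic}, with all $g_c=1$, gives a cocycle $\theta_0$ with localizations $t_v$ on $S$. We then apply it repeatedly, with trivial local classes, to get cocycles $\theta_{1,i}$, $\theta_{2,j}$ and finally $\theta_{3,l}$, for $1\leq i,j,l\leq q$. Each time we use a field containing $K_1$ through whose Galois group all the cochains chosen earlier in this step factor. As the set of places we use the union of $S$ with the places ramified in that field.

The $g_c$ will always lie in $[\Omega_{K_1},\Omega_{K_1}]$. So all auxiliary places split in $K_1$, and at an auxiliary place of one cocycle all the others vanish on $\Omega_v$. By part (b) of the proposition it follows that
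\begin{equation}\label{onto}\text{the cocycles jointly map $\Omega_{K_1}$ onto the product of the copies of $L$,}\end{equation}
since the image is an $\Omega$-submodule containing every basis element.

For $\theta_{1,i}$ and $\theta_{2,j}$ we take all $g_c=1$. The class $\theta_{1,i}\cup\theta_{2,j}\in H^2(k,L\otimes L)$ is trivial at every place, and $L\otimes L$ is free. So we can next choose $u_{ij}\in C^1(\Omega,A\otimes A)$ with $du_{ij}=\theta_{1,i}\cup\theta_{2,j}$. The $u_{ij}$ are additive on $[\Omega_{K_1},\Omega_{K_1}]$, and for $g,h\in\Omega_{K_1}$
\[u_{ij}([g,h])=\pm\big(\theta_{1,i}(g)\otimes\theta_{2,j}(h)-\theta_{1,i}(h)\otimes\theta_{2,j}(g)\big).\]
By (\ref{onto}) they jointly map $[\Omega_{K_1},\Omega_{K_1}]$ onto $(A\otimes A)^{q^2}$. As the $e_c$ generate the group $A$, we can choose $g_{l,c}\in[\Omega_{K_1},\Omega_{K_1}]$ with
\begin{equation}\label{choice}\Phi\Big(\sum_cu_{ij}(g_{l,c})\otimes e_c\Big)=f(i,j,l)\qquad\text{for all }i,j,l.\end{equation}
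We construct $\theta_{3,l}$ using $g_{l,1},\dots,g_{l,r}$.

Let $S'$ be the set of places used for $\theta_{3,1}$. All the $\theta_{3,l}$ are coboundaries at each $v\in S'$. For a cocycle $\theta$ and $h\in\Omega_{K_1}$ we have $\theta(hgh^{-1})=\theta(g)+(1-g)\theta(h)$. So by (\ref{onto}) we can choose $\Omega_v$, for $v\in S'$, such that all the $\theta_{3,l}$ vanish identically on it. At the auxiliary places of the $\theta_{3,l}$ we take $\Omega_v$ as in Proposition \ref{cyclic}.

\medskip\noindent\emph{Step 3: the obstructions.}
Put $\theta_{a,0}=0$ for $a=1,2,3$. For $0\leq i,j,l\leq q$ consider the global section
\[\psi_{ijl}=\theta_0+\theta_{1,i}+\theta_{2,j}+\theta_{3,l}\]
of $\D_M$. We lift it to an adelic section $s^{ijl}$ of $\E_M$ as follows.
\begin{itemize}
\item At $v\in S$ we take a conjugate of $s_v$.
\item At an auxiliary place the cocycle is a homomorphism $\Omega_v\to M$ with cyclic image. For $e=|N_M|$ we have $\Omega_v^{\rm ab}/e\cong(\Z/e\Z)^2$, so it lifts to a cyclic subgroup $\langle x\rangle$ of $N_M$. We take a lift with image in $\langle x\rangle\times U_1$.
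\item At the other places we take a $U_1$-unramified lift, obtained by lifting the Frobenius.
\end{itemize}
We make these choices so that $s_v^{ijl}$ depends only on the restriction of $\psi_{ijl}$ to $\Omega_v$. The section $s^{ijl}$ is admissible, as $K_1\supseteq F$.

Write $\psi=\psi_{ijl}$ and let $\E'$ be the preimage of its image under $\E_M\to\D_M$. This is an extension with kernel $N'$ which embeds in $\E$, and by (\ref{onto}) it maps onto $Q$. By Lemma \ref{rigid}(b), for the level $U\cap\E'$, every $F$-rigid class of $\E'$ is represented by a cocycle $\beta-\eta$ with $\beta\in C^2(Q,\mu_n)$ and $\eta\in C^2(\Omega,\mu)$. Since $d\beta=d\eta$, we have $\beta\in B$ and $d\eta=\psi^*\omega_\beta$.

Conversely such an $\eta$ exists for every $\beta\in B$, because $H^3(\Omega,\mu)=0$. By reciprocity
\[o_{ijl}(\beta)=\langle\beta-\eta,s^{ijl}\rangle\]
does not depend on $\eta$, and so it is additive in $\beta$. For $\beta\in B_0$ we may take $\eta=\psi^*\beta'$, and Lemma \ref{smalllevel} gives $o_{ijl}(\beta)=\sum_{v\in S}b_\beta(s_v)=0$. Hence $o_{ijl}\in\Lambda$. It remains to show that some $o_{ijl}$ is zero.

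\medskip\noindent\emph{Step 4: the triple difference.}
Fix $i,j,l\geq1$ and $\beta\in B$. For $J\subseteq\{1,2,3\}$ let $\psi_J$, $s^J$, $\eta_J$, $o_J$ be the objects obtained by replacing by $0$ the indices in the positions outside $J$. The homomorphism
\[\Theta=(\theta_{1,i},\theta_{2,j},\theta_{3,l},\psi_{000}):\Omega\to A^3\rtimes\Delta\]
satisfies $\pi_J\Theta=\psi_J$ in $\Delta$. By Lemma \ref{cubic}, the cochains $\sum_J\varepsilon_J\eta_J$ and $\Theta^*\lambda_\beta+\alpha_\beta(u_{ij}\cup\theta_{3,l})$ have the same coboundary. By reciprocity, $\sum_J\varepsilon_Jo_J(\beta)=\sum_v\inv_v(z_v)$, where $z_v$ is the following cocycle on $\Omega_v$:
\[z_v=\sum_J\varepsilon_J(s^J_v)^*\beta-\Theta^*\lambda_\beta-\alpha_\beta(u_{ij}\cup\theta_{3,l}).\]

If one of $\theta_{1,i},\theta_{2,j},\theta_{3,l}$ vanishes on $\Omega_v$, the terms of the first sum cancel in pairs and $\Theta^*\lambda_\beta=0$ on $\Omega_v$. Thus $z_v=0$ whenever $\theta_{3,l}$ vanishes on $\Omega_v$. This covers $S'$ and the auxiliary places of the other cocycles. At a place outside $S'$ which is not auxiliary, $z_v$ is inflated from $\hat\Z$, so its invariant is zero.

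There remain the places $v\in P_c$ belonging to $\theta_{3,l}$, where $z_v=-\alpha_\beta(u_{ij}\cup\theta_{3,l})$. On $\Omega_v$ the cochain $u_{ij}$ is the unramified homomorphism which sends the Frobenius to $u_{ij}(g_{l,c})$. By Proposition \ref{cyclic}(b) we get, with a universal sign,
\[\inv_v(z_v)=\pm\Phi(u_{ij}(g_{l,c})\otimes e_c)(\beta).\]
Since $|P_c|\equiv1\pmod d$, formula (\ref{choice}) gives $\sum_J\varepsilon_Jo_J=\pm f(i,j,l)$. So $\pm o_{ijl}$ is the sum of $f(i,j,l)$ and of functions of at most two of the indices. By Lemma \ref{smith} it has a zero.
\end{proof}

\subsection{Realizable classes for solvable groups}

We first write $[\oo_K]$ as a sum of local terms. Let $T'$ be the quotient of $T$ by the finite constant subgroup $\Det(G)\cong G^{\rm ab}$, and let $\rho$ be $\Det$ followed by $T\to T'$. Fix a finite set $\Sigma$ of places containing the infinite ones, the divisors of $|G|$ and primes generating $\cl(k)$. Let $V_v=\rho(\oo_v[G]^*)$ for $v\in\Sigma$, and let $V_v$ be the maximal compact subgroup of $T'(k_v)$ otherwise. The $V_v$ are open, so
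\[C=T'(\A_k)/T'(k)\prod_vV_v\]
is finite, by the finiteness of class numbers of tori. We write it additively.

\begin{lemma}\label{injective}
The natural homomorphism $j:\cl(\oo_k[G])\to C$ is injective.
\end{lemma}

\begin{proof}
The preimage of $V_v$ in $T(k_v)$ is $\Det(\oo_v[G]^*)$. Indeed this group contains $\Det(G)$, and for $v\notin\Sigma$ it is the maximal compact subgroup. Suppose that $x\in T(\A_k)$ maps into $t'\prod_vV_v$, with $t'\in T'(k)$. A preimage $t\in T(\bar k)$ of $t'$ generates an abelian extension of $k$ which is split at $\Sigma$. It is unramified at $v\notin\Sigma$, where the tori are unramified and the isogeny has degree prime to $v$. So $t\in T(k)$, and $x\in t\prod_v\Det(\oo_v[G]^*)$.
\end{proof}

For a tame homomorphism $\phi_v:\Omega_v\to G$, let $r_v$ be the resolvend of an $\oo_v[G]$-generator of the integers of its algebra. Then $\rho(r_v)\in T'(k_v)$, and its class $c_v(\phi_v)\in C$ depends only on the conjugacy class of $\phi_v$. If $\phi_v$ is unramified at a finite place, then $r_v\in\oo_v^{\rm nr}[G]^*$, where $\oo_v^{\rm nr}$ is the ring of integers of the maximal unramified extension. In that case $c_v(\phi_v)=0$ if $v\notin\Sigma$. For a global generator $r$ we have $\rho(r)\in T'(k)$. So Theorem \ref{homdescription} gives, for the algebra $K$ of any tame $\phi:\Omega\to G$,
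\begin{equation}\label{sum}j([\oo_K])=\sum_vc_v(\phi|_{\Omega_v}).\end{equation}

From now on $\E=G\times\Omega$, and sections are identified with homomorphisms to $G$. The letter $\iota$ runs over the finitely many injective homomorphisms $\mu_e\to G$, for all $e$. The image of $\Nn_\iota$ in $\Omega$ is $\Omega_{E_\iota}$, for a subfield $E_\iota$ of $k(\mu_e)$. For finite $v$, let $\phi_{v,g}$ be the unramified homomorphism which sends the Frobenius to $g$.

The tame quotient of $\Omega_v$ is the semidirect product of tame inertia and the stabilizer of a compatible system of roots of a uniformizer $\pi$. Hence every tame homomorphism has the form
\begin{equation}\label{tame}\phi_v=\phi^0_v[\iota,\pi],\qquad\text{with }\phi_v^0=\phi_{v,g}\text{ and }v\nmid e.\end{equation}
At an infinite place we use the same formula with $\phi^0_v$ trivial, $e=|\phi_v(\Omega_v)|$ and $\pi=-1$. In all cases $\Omega_v\subseteq\Omega_{E_\iota}$. So $\Omega_v$ determines a place of $E_\iota$ with completion $k_v$, and we view $\pi$ as an idele of $E_\iota$ supported there.

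The next lemma restates the local results of \cite{AM} in our notation.

\begin{lemma}\label{local}
\begin{enumerate}
\item[(a)] For finite $v$, the map $g\mapsto c_v(\phi_{v,g})$ is a homomorphism. It is zero for almost all $v$.
\item[(b)] For each $\iota$ there is a continuous homomorphism $\Psi_\iota$ from the idele class group of $E_\iota$ to $C$ such that $c_v(\phi_v)=c_v(\phi_v^0)+\Psi_\iota(\pi)$ in (\ref{tame}).
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $r_g$ be a generator for $\phi_{v,g}$, so that $\mathrm{Fr}(r_g)=r_gg$, and put $z=r_gr_hr_{gh}^{-1}$. Then $z^{-1}\mathrm{Fr}(z)$ is a product of commutators in $\oo_v^{\rm nr}[G]^*$. For each $a\geq1$, the group $(\oo_v^{\rm nr}/\pi^a)[G]^*$ consists of the geometric points of a connected algebraic group over the residue field (the Greenberg transform). Its commutator subgroup is connected. By Lang's theorem that subgroup contains $y$ with $y^{-1}\mathrm{Fr}(y)=z^{-1}\mathrm{Fr}(z)$, and then $zy^{-1}$ is fixed by $\mathrm{Fr}$. So modulo $\pi^a$ the element $z$ is a unit of $\oo_v[G]$ times a product of commutators. As $\oo_v[G]^*$ is compact, letting $a$ grow gives $\Det z\in\Det(\oo_v[G]^*)$, as required.

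(b) Consider the orthogonal idempotents $\epsilon_i=\frac1e\sum_{\zeta\in\mu_e}\zeta^{-i}\iota(\zeta)$ and the cocharacter $w(x)=\sum_{i=0}^{e-1}x^i\epsilon_i$. We have $w=\iota$ on $\mu_e$, and ${}^\gamma\epsilon_i=g^{-1}\epsilon_ig$ for $(g,\gamma)\in\Nn_\iota$. So $\rho(w(x))=w'(x^e)$ for a cocharacter $w'$ of $T'$ defined over $E_\iota$. Let $\Psi_\iota$ be induced by $w'$ and the norm $T'(\A_{E_\iota})\to T'(\A_k)$.

Let $\varpi=\sqrt[e]\pi$, let $r_0$ be a generator for $\phi_v^0$, and put $r=r_0w(\varpi)$. For $\gamma\in\Omega_v$,
\[{}^\gamma r=r_0\,w(\gamma\varpi)\,\phi_v^0(\gamma)=r\,\phi_v(\gamma).\]
Since $\rho(r)=\rho(r_0)w'(\pi)$, it suffices to see that $r$ generates the integers for $\phi_v$. This is clear if $v$ is infinite. Otherwise we extend scalars to $\oo_v^{\rm nr}$. The module becomes that of the integral $r'$ with ${}^\gamma r'=r'\iota(\gamma\varpi/\varpi)$ for $\gamma$ in inertia, namely
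\[\bigoplus_{i=0}^{e-1}\oo_v^{\rm nr}[G]\,\epsilon_i\varpi^i=\oo_v^{\rm nr}[G]\,w(\varpi)=\oo_v^{\rm nr}[G]\,r.\qedhere\]
\end{proof}

Fix a field $F$ containing the Hilbert class field of $k$ and the abelian extensions of the $E_\iota$ which correspond to the kernels of the $\Psi_\iota$. Then
\begin{equation}\label{harmless}c_v(\phi_v)=0\quad\text{if $v\notin\Sigma$ and either $\phi_v$ is unramified or $v$ splits in $F$.}\end{equation}
Let $\mathcal B$ be the group of $F$-rigid classes of $G\times\Omega$ which vanish on $1\times\Omega$. It is finite by Lemma \ref{rigid}. For tame $\phi_v$ put
\[\delta_v(\phi_v)=\big(c_v(\phi_v),\ b\mapsto b(\phi_v)\big)\in C\times\mathcal B^\vee.\]

\begin{lemma}\label{localbrauer}
Lemma \ref{local} holds for $\delta_v$ in place of $c_v$, with homomorphisms $\tilde\Psi_\iota=(\Psi_\iota,\Psi'_\iota)$ into $C\times\mathcal B^\vee$. If $c$ is prime to $e$, then $E_{\iota^c}=E_\iota$ and $\Psi'_{\iota^c}=c\,\Psi'_\iota$.
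\end{lemma}

\begin{proof}
By Hilbert's Theorem 90, each $b\in\mathcal B$ is inflated from $H^2(G,k^*)$. The valuation at $v$ maps it to $H^2(G,\Z)=\hom(G,\Q/\Z)$, and $b(\phi_{v,g})$ is the value of this character at $g$. This gives (a).

The kernel of $\Nn_\iota\to\Omega_{E_\iota}$ is the centralizer of $\iota(\mu_e)$ in $G$, and $\kappa_{b,\iota}$ vanishes on it by Lemma \ref{rigid}(a). So $\kappa_{b,\iota}$ is a character of $\Omega_{E_\iota}$. Let $\Psi'_\iota(a)(b)$ be the value of $\pm\frac1e\kappa_{b,\iota}$ on the Artin symbol of $a$. Then (b) follows from Lemma \ref{twist}. By the definitions, $\Nn_{\iota^c}=\Nn_\iota$ and $\kappa_{b,\iota^c}=c\,\kappa_{b,\iota}$.
\end{proof}

Let $D$ be the subgroup of $C\times\mathcal B^\vee$ generated by the images of the $\tilde\Psi_\iota$ and by the elements $\delta_v(\phi_{v,g})$. We can now prove the main result.

\begin{teo}\label{main}
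Let $k$ be a number field and $G$ a finite solvable group. Then
\[\R(\oo_k[G])=\{x\in\cl(\oo_k[G]):\ (j(x),0)\in D\}.\]
In particular $\R(\oo_k[G])$ is a group, and it contains the classes of all tame $G$-Galois algebras. Given a finite set $S$ of places, each of its elements is realized by a tame $G$-extension which is unramified at $S$ and has no nontrivial unramified subextension.
\end{teo}

\begin{proof}
Let $\phi:\Omega\to G$ be tame, with algebra $K$. By (\ref{sum}) and reciprocity, $(j([\oo_K]),0)=\sum_v\delta_v(\phi|_{\Omega_v})$. This lies in $D$ by Lemma \ref{localbrauer}.

Conversely let $(j(x),0)\in D$. By Lemma \ref{localbrauer} we can write
\[(j(x),0)=\sum_{v\in S_1,\ v\nmid\infty}\delta_v(\phi_{v,g_v})+\sum_\iota\tilde\Psi_\iota(a_\iota),\]
where $S_1\supseteq S\cup\Sigma$ is a finite set outside which $\delta_v$ vanishes on unramified homomorphisms. Put $\phi_v=\phi_{v,g_v}$ at the finite places of $S_1$.

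By Chebotarev's theorem we can choose, for each $\iota$, a prime of $E_\iota$ whose uniformizers have the same images as $a_\iota$ under $\tilde\Psi_\iota$ and under the norm to $\cl(k)$. We take these primes over distinct places $v_\iota\notin S_1$, with $v_\iota$ split in $E_\iota$. For $v=v_\iota$ let $\Omega_v\subseteq\Omega_{E_\iota}$ belong to the chosen prime. Take $g\in G$ with $(g,\mathrm{Fr})\in\Nn_\iota$ and put $\phi_v=\phi_{v,g}[\iota,\pi]$. At all other places, including the infinite ones, let $\phi_v$ be trivial.

Then $\sum_v\delta_v(\phi_v)=(j(x),0)$. So $(\phi_v)_v$ is orthogonal to $\mathcal B+\br(k)$, which is the group of all $F$-rigid classes. We apply Theorem \ref{embedding} with $U_0=1\times\Omega$, $S_0=S_1\cup\{v_\iota\}_\iota$ and $s^0_v=\phi_v$; condition (\ref{real}) is clear. We get $\phi:\Omega\to G$ which is conjugate to $\phi_v$ at each $v\in S_0$, and whose other ramified places split in $F$. It is tame, as $S_0$ contains the divisors of $|G|$, and it is unramified at $S$.

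The subgroup generated by the images of the inertia groups contains a conjugate of every cyclic subgroup $\iota(\mu_e)$. A finite group is not the union of the conjugates of a proper subgroup, so this subgroup is $G$. Hence $\phi$ defines a field $K$ with group $G$ and with no nontrivial unramified subextension. By (\ref{sum}) and (\ref{harmless}) we have $j([\oo_K])=j(x)$, and so $[\oo_K]=x$ by Lemma \ref{injective}.
\end{proof}

We finish by returning to Steinitz classes. Let $W(k,E)$ be the image of the norm $\cl(E)\to\cl(k)$. For $\tau\in G$ of order $e$, let $E_\tau$ be the subfield of $k(\mu_e)$ fixed by those $k$-automorphisms $\zeta\mapsto\zeta^c$ for which $\tau^c$ is conjugate to $\tau$. Thus $E_\tau=E_\iota$ if $\tau$ generates the image of $\iota$.

\begin{teo}\label{steinitz}
Let $k$ be a number field and $G$ a finite solvable group. As $K$ runs over the tame $G$-extensions of $k$, the tuples $(\st(K^H/k))_{H\leq G}$ form a subgroup of $\prod_H\cl(k)$. In particular $\rt(k,G)$ is a group. If $G$ is any group of odd order, then for every subgroup $H$
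\[\{\st(K^H/k)\}_K=\prod_{\tau\in G}W(k,E_\tau)^{\ind_H(\tau)/2},\]
and in particular
\[\rt(k,G)=\prod_{\tau\in G}W(k,E_\tau)^{\frac{o(\tau)-1}{2}\frac{|G|}{o(\tau)}},\]
where $o(\tau)$ is the order of $\tau$.
\end{teo}

\begin{proof}
The first statements follow from Theorem \ref{main} and Lemma \ref{forget}. Let $|G|$ be odd, so that $G$ is solvable by the Feit--Thompson theorem. By (\ref{tame}), a prime with inertia group $\langle\tau\rangle$ splits in $E_\tau$, so Lemma \ref{forget} gives the inclusion $\subseteq$.

Conversely let $\tau\neq1$ generate the image of $\iota$, and let $y\in W(k,E_\tau)$ be the norm of an idele class $a$ of $E_\iota$. Put $a_\iota=a^2$ and $a_{\iota^2}=a^{-1}$, and take all other $a_{\iota'}$ and all $g_v$ trivial. By Lemma \ref{localbrauer}, $\Psi'_\iota(a^2)+\Psi'_{\iota^2}(a^{-1})=0$. So the construction in the proof of Theorem \ref{main} applies to these data and gives a tame $G$-extension $K$. The primes $v_\iota$ and $v_{\iota^2}$ have classes $y^2$ and $y^{-1}$ and inertia groups conjugate to $\langle\tau\rangle$. The other ramified primes are principal, by the choice of the $v_{\iota'}$ and of $F$. Hence $\st(K^H/k)=y^{\ind_H(\tau)/2}$. These classes generate the right side, and the left side is a group.
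\end{proof}

The last product is the group $\mathcal W(k,G)$ of \cite{CC}. Together with the ramification conditions in Theorem \ref{main}, this shows that every group of odd order is very good in the sense of that paper, which answers the question posed at the end of its Section 2.

\end{document}
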